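\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,a4wide}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\bS}{\mathbb{S}}\newcommand{\Y}{\mathbb{Y}}
\newcommand{\calA}{\mathcal{A}}\newcommand{\calB}{\mathcal{B}}\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}\newcommand{\calF}{\mathcal{F}}\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}\newcommand{\calM}{\mathcal{M}}\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\frakU}{\mathfrak{U}}
\newcommand{\Coh}{\mathbf{Coh}}\newcommand{\Mod}{\mathbf{Mod}}\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\coha}{\mathbf{HA}}\newcommand{\Sh}{\mathbf{Sh}}
\newcommand{\HBM}{\mathsf{H}^{\mathsf{BM}}_\bullet}\newcommand{\Hb}{\mathsf{H}^\bullet}
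\newcommand{\Hss}{\mathsf{H}^{\mathsf{ss}}}
\newcommand{\sst}{\mathsf{ss}}\newcommand{\vir}{\mathsf{vir}}
\newcommand{\Hom}{\mathsf{Hom}}\newcommand{\RHom}{\mathsf{RHom}}\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\End}{\mathsf{End}}\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\ch}{\mathsf{ch}}\newcommand{\ev}{\mathsf{ev}}\newcommand{\res}{\mathsf{res}}
\newcommand{\eu}{\mathsf{eu}}\newcommand{\hgt}{\mathsf{ht}}
\newcommand{\rk}{\operatorname{\mathsf{rk}}}
\newcommand{\BGm}{\mathsf{B}\mathbb{G}_m}

\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
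\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{recollection}[theorem]{Recollection}
\numberwithin{equation}{section}

\title{The cohomological Hall algebra of a del Pezzo surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the cohomological Hall algebra of all coherent sheaves, of every rank, on an arbitrary complex del Pezzo surface. No equivariant parameter is used and the algebra is not localized.

The algebra is topologically generated by virtual tautological classes and by classes of length one sheaves, and it satisfies a PBW theorem. We identify it with the completion of an explicit algebra of sequences of symmetric rational functions, multiplied by a shuffle formula whose kernel is given by the Euler form of the surface. In rank zero, this describes the algebra of Hecke operators of modifications along all points and curves of the surface.
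\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We compute the cohomological Hall algebra (COHA) of the category of all coherent sheaves on a del Pezzo surface. Let us first recall the problem and what is known about it.

The COHA of a smooth projective surface is the Borel--Moore homology of its stack of coherent sheaves, with the convolution product given by short exact sequences \cite{KV,PS}. This stack is singular and not quasi-compact, so the COHA is a topological algebra. We use the framework of Diaconescu, Porta, Sala, Schiffmann and Vasserot \cite{DPSSV1}. Their introduction singles out the explicit description of these algebras as a central problem. It was solved for $0$-dimensional sheaves in \cite{MMSV}, and left open for the full COHA.

In positive dimension, most of the progress concerns symplectic surfaces. Generators for the COHA of Higgs sheaves on a curve were found in \cite{SS}. The nilpotent COHA of a Kleinian resolution was identified in \cite{DPSSV3} with a limit of quotients of one half of an affine Yangian. For a symplectic surface, the COHA contains a dense enveloping algebra, whose primitive elements of dimension one are tautological \cite{DHKSV}. Outside the symplectic case, the semistable COHAs of one-dimensional sheaves of a fixed slope on $\PP^2$ appear in \cite{KLMP}, and COHAs of curves are studied in \cite{JL}.

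For preprojective algebras, the standard description consists of a set of generators and an embedding into a shuffle algebra \cite{SV}. There, injectivity depends on a torus action. We obtain a description of this kind for the full COHA of every del Pezzo surface, although those of degree at most $5$ admit no nontrivial torus action.

\subsection{Main results}

Let $X$ be a complex del Pezzo surface, let $K(X)$ be its Grothendieck group, and let $\delta$ be the class of a point. We write $F(N)\coloneqq F\otimes\omega_X^{-N}$, and similarly for classes. Let $\Coh_\alpha$ be the derived stack of coherent sheaves of class $\alpha$, and set
\[
\coha_X\coloneqq\bigoplus_{\alpha\in K(X)}\coha_\alpha\ ,\qquad \coha_\alpha\coloneqq\lim_{\frakU\subset\Coh_\alpha}\HBM(\frakU;\Q)\ ,
\]
where $\frakU$ runs over quasi-compact open substacks.

Let $\bS$ be the polynomial $\Q$-algebra on symbols $\ch_k(G)$, with $k\geq1$, additive in $G\in K(X)$. It acts on $\coha_\alpha$, the symbol $\ch_k(G)$ acting by $\ch_k(\RHom_X(G,\calF))$ for the universal sheaf $\calF$. The stack $\Coh_\alpha$ is quasi-smooth, and the truncation of $\Coh_\delta$ is $X\times\BGm$. So each $f\in\bS$ gives classes
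\[
\tau_\alpha(f)\coloneqq f\cap[\Coh_\alpha]^\vir\in\coha_\alpha\ ,\qquad \pi(f)\coloneqq f\cap[X\times\BGm]\in\coha_\delta\ .
\]
We use a twisted Gieseker stability, and write $\Hss_\beta$ for the Borel--Moore homology of the semistable locus in $\Coh_\beta$. A \emph{type} of $\alpha$ is a decomposition $\alpha=\beta_1+\dots+\beta_k$ that satisfies the numerical conditions of a Harder--Narasimhan filtration (Definition~\ref{def:type}).

\begin{theoremintro}[Theorem~\ref{thm:PBW}]\label{thm:A}
The classes $\tau_\alpha(f)$ and $\pi(f)$ generate a dense subalgebra of $\coha_X$. The restrictions $\coha_\beta\to\Hss_\beta$ are surjective and, for any choice of graded linear sections, multiplication gives an isomorphism
\[
\prod_{\text{types }(\beta_1,\dots,\beta_k)\text{ of }\alpha}\Hss_{\beta_1}\otimes\dots\otimes\Hss_{\beta_k}\xrightarrow{\ \sim\ }\coha_\alpha\ .
\]
\end{theoremintro}

To describe the multiplication, we fix a suitable tilting bundle $T=E_1\oplus\dots\oplus E_n$. Put $d_i(\alpha)\coloneqq\chi(E_i,\alpha)$, and write the Euler form as $\chi(\alpha,\beta)=\sum_{i,j}\chi_{ij}d_i(\alpha)d_j(\beta)$. Consider rational functions in variables $x_{i,a}$, with $1\leq a\leq d_i(\alpha)$, which are symmetric for each $i$. We multiply them by the rule
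\begin{equation}\label{eq:shuffle}
f\star g\coloneqq\sum_{\text{shuffles}}f(x')\,g(x'')\prod_{i,j}\prod_{a,b}\big(x''_{j,b}-x'_{i,a}\big)^{-\chi_{ij}}\ .
\end{equation}
Apart from polynomials, we need a single rational function $\varpi$, of class $\delta$ and degree $-1$. It is the normalized multidegree of the variety of modules associated with points of $X$ (Definition~\ref{def:varpi}).

\begin{example}\label{ex:intro}
For $X=\PP^2$ and $T=\calO(2)\oplus\calO(1)\oplus\calO$, we have $d(\delta)=(1,1,1)$ and
\[
(\chi_{ij})=\begin{pmatrix}1&-3&3\\0&1&-3\\0&0&1\end{pmatrix},\qquad
\varpi=\frac{u^2+uv+v^2}{(u+v)^3}\ ,\qquad u=x_2-x_1\ ,\quad v=x_3-x_2\ .
\]
\end{example}

Writing $G(N)=\sum_i g_i[E_i]$, we define a ring morphism $f\mapsto f^{(N)}$ from $\bS$ to symmetric polynomials by
\begin{equation}\label{eq:fN}
\ch_k(G)^{(N)}\coloneqq\frac1{k!}\sum_{i,a}g_i\,x_{i,a}^k\ .
\end{equation}
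Now consider sequences $(g_N)_N$ in which $g_N$ is a function of class $\alpha(N)$. We identify two sequences if they agree for $N\gg0$, and we multiply termwise. Let $\Y_X$ be the algebra generated by the sequences $(f^{(N)})_N$ in each degree $\alpha$ which is the class of a nonzero sheaf, and by the sequences $(\varpi f^{(N)})_N$ in degree $\delta$. Each type of $\alpha$ defines a subspace of $\Y_X$, by an explicit ideal membership condition on the numerators of the $g_N$ (Definition~\ref{def:Y}). Let $\widehat{\Y}_X$ be the resulting completion.

\begin{theoremintro}[Theorem~\ref{thm:main}]\label{thm:B}
For every del Pezzo surface $X$, the shuffle product extends continuously to $\widehat{\Y}_X$, and there is an isomorphism of topological algebras
\[
\widehat{\Y}_X\xrightarrow{\ \sim\ }\coha_X\ ,\qquad (f^{(N)})_N\longmapsto\tau_\alpha(f)\ ,\quad(\varpi f^{(N)})_N\longmapsto\pi(f)\ .
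\]
\end{theoremintro}

Restricting to classes of rank zero, we get the COHA of torsion sheaves. This is the algebra of Hecke operators along all curves of $X$, which receives the nilpotent COHAs of these curves defined in \cite{DPSSV1}.

\begin{remark}
Theorem~\ref{thm:B} turns every relation among the generators into a statement about symmetric polynomials. It does not provide a finite list of defining relations. The function $\varpi$ cannot be omitted, since $[\Coh_\delta]^\vir$ has dimension $0$ whereas $X\times\BGm$ has dimension $1$. We write it in closed form only for $\PP^2$ and $\PP^1\times\PP^1$.
\end{remark}

The idea of approximating coherent sheaves by twists of a category of modules is taken from \cite{DPSSV3}. In our setting it rests on the following comparison, where $A\coloneqq\End(T)$.

\begin{theoremintro}[Theorem~\ref{thm:comparison}]\label{thm:C}
Fix a class $\beta$ and a bounded family of sheaves. For $N\gg0$, the functor $F\mapsto\Hom(T,F(N))$ identifies the subsheaves of class $\beta$ of any member of the family with the submodules of class $\beta(N)$. It also identifies the semistable sheaves of class $\beta$ with the semistable $A$-modules of class $\beta(N)$.
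\end{theoremintro}

The first half is an analogue of Gotzmann's persistence theorem \cite{Got}. The second half is in the spirit of \cite{AK}, of the large volume limit of \cite{Bri}, and of \cite{Mai}, which treats $\PP^2$ and $\PP^1\times\PP^1$.

Forgetting the relations of $A$ maps its COHA to the shuffle algebra, as in \cite{YZ,SV}. The main point is that this map loses no information about sheaves. On the semistable locus we prove this by Poincar\'e duality on projective moduli spaces of framed modules, using the diagonal argument of \cite{ES,KW}, and by means of \cite{MMSV} in dimension zero. The Euler class argument of Atiyah and Bott \cite{AB} then extends it to all strata.

\subsection*{Structure of the paper}

In \S\ref{sec:strata} we choose $T$ and exhaust $\Coh_\alpha$ by quasi-compact opens. In \S\ref{sec:shuffle} we compare sheaves with modules and define $\widehat{\Y}_X$. The semistable loci are treated in \S\ref{sec:ss}, and Theorems~\ref{thm:A} and~\ref{thm:B} are proved in \S\ref{sec:main}. Appendix~\ref{app} contains the proof of Theorem~\ref{thm:C}.

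\subsection*{Notation}

We set $H\coloneqq-K_X$ and $h\coloneqq H^2$. Slope semistability always refers to $H$. Let $K^+\subset K(X)$ be the set of classes of nonzero sheaves. It consists of the classes of positive rank, the classes of rank zero with nonzero effective $c_1$, and the positive multiples of $\delta$.

Homology has rational coefficients, and limits and products of graded spaces are taken degree by degree. We write $\eu$ for the Euler class. The Hall product is $y'*y''\coloneqq p_*q^!(y'\boxtimes y'')$, where the quasi-smooth map $q$ sends $0\to F'\to F\to F''\to0$ to $(F',F'')$ and the proper map $p$ sends it to $F$. Thus the subobject comes first; the other convention gives the opposite algebra.

\section{Harder--Narasimhan strata}\label{sec:strata}

This section fixes the tilting bundle and the associated stability condition.

\subsection{The tilting bundle}

Given $b\in\Q$, put $\theta\coloneqq H\cdot c_1-b\rk$ and $\mu\coloneqq\theta/\rk$.

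\begin{lemma}\label{lem:tilting}
There exist a vector bundle $T=E_1\oplus\dots\oplus E_n$ and a number $b\in\Q$ such that:
\begin{enumerate}
\item the $E_i$, suitably ordered, form a full strong exceptional collection, and $A\coloneqq\End(T)$ has global dimension at most $2$;
\item each $E_i$ is slope semistable, and $\mu(E_i)>0>\mu(E_i(-1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every del Pezzo surface carries a geometric helix (\cite{KN}, see \cite[\S1.3 and \S8]{BS}). This is a sequence of sheaves $(G_i)_{i\in\Z}$ such that $G_{i+n}=G_i(1)$, any $n$ consecutive terms form a full exceptional collection, and $\Ext^{>0}(G_i,G_j)=0$ for $i<j$. An exceptional sheaf $G$ is either locally free or a line bundle on a $(-1)$-curve \cite{KO}. In the second case $\Ext^1(G,G(1))\neq0$, so the $G_i$ are locally free.

Let $C\in|H|$ be a smooth elliptic curve. Since $\Ext^1(G_i,G_i(-1))=\Ext^1(G_i,G_i)^\vee=0$, the bundle $G_i|_C$ is simple, hence stable. Thus $G_i$ is slope semistable.

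Put $m_i\coloneqq H\cdot c_1(G_i)/\rk G_i$. By Riemann--Roch,
\[
\rk G_i\cdot\rk G_{i+1}\cdot(m_{i+1}-m_i)=\chi(G_i,G_{i+1})-\chi(G_{i+1},G_i)\geq0\ .
\]
As $m_{i+n}=m_i+h$, we may reindex so that $m_0<m_1$. Take $b$ strictly between $m_0$ and $m_1$, and $T\coloneqq G_1\oplus\dots\oplus G_n$. Then (2) holds.

The algebra $A$ has finite global dimension, which is therefore the largest $k$ with $\Ext^k_A(A^\vee,A)\neq0$. Under the tilting equivalence, the injective module $A^\vee$ corresponds to $T(-1)[2]$. So this group is $\Ext^{k-2}(T(-1),T)$, which vanishes for $k>2$.
\end{proof}

\begin{notation}
We fix $T$ and $b$ as in the lemma, and set
\[
\lambda(\alpha)\coloneqq\chi(T,\alpha)\ ,\qquad t\coloneqq\rk T\ ,\qquad \gamma\coloneqq\frac{t}{2h}\ ,\qquad\kappa\coloneqq b-\frac{H\cdot c_1(T)}{t}+\frac h2\ .
\]
When $\lambda(\alpha)>0$, we put $\sigma(\alpha)\coloneqq-\theta(\alpha)/\lambda(\alpha)$.
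\end{notation}

For a class $\alpha$ of rank $r$, Riemann--Roch gives
\begin{equation}\label{eq:twist}
\theta(\alpha(N))=\theta(\alpha)+Nhr\ ,\qquad
\lambda(\alpha(N))=\lambda(\alpha)+tN\big(\theta(\alpha)+\kappa r\big)+\tfrac12thrN^2\ .
\end{equation}
Suppose that $r>0$ and that $\alpha$ satisfies the Bogomolov inequality $c_1^2\geq2r\,\ch_2$, as slope semistable sheaves do. Put $\xi\coloneqq c_1(\alpha)/r-c_1(T)/t+H/2$. By Riemann--Roch and the Hodge index theorem, there is a constant $C_0$, depending only on $T$, such that
\begin{equation}\label{eq:bog}
\lambda(\alpha)/r\ \leq\ \tfrac t2\,\xi^2+C_0\ \leq\ \gamma\big(\mu(\alpha)+\kappa\big)^2+C_0\ .
\end{equation}

\subsection{Stability}

For $\beta\in K^+$ of dimension $2$, $1$ or $0$ respectively, set
\[
\mathsf{p}(\beta)\coloneqq\Big(0,\frac{\theta(\beta)}{\rk\beta},\frac{\lambda(\beta)}{\rk\beta}\Big)\ ,\qquad\Big(1,\frac{\lambda(\beta)}{\theta(\beta)},0\Big)\ ,\qquad(2,0,0)\ .
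\]
We order these triples lexicographically. By \eqref{eq:twist}, for fixed $\beta,\beta'\in K^+$ and $N\gg0$,
\begin{equation}\label{eq:order}
\mathsf{p}(\beta)\leq\mathsf{p}(\beta')\iff\sigma(\beta(N))\leq\sigma(\beta'(N))\ .
\end{equation}
A nonzero sheaf $F$ is \emph{semistable} if $\mathsf{p}(F')\leq\mathsf{p}(F)$ for all nonzero subsheaves $F'$. This is $T$-twisted Gieseker semistability. Semistable sheaves are pure, and those of class $\beta$ form a quasi-compact open substack $\Coh^\sst_\beta$. Every sheaf has a Harder--Narasimhan filtration, whose numerical invariants are constructible in families; see \cite{Yos} and \cite[\S\S1.3, 2.3, 3.3]{HL}.

\begin{lemma}\label{lem:ext}
Let $F,F'$ be semistable, with $\mathsf{p}(F)\geq\mathsf{p}(F')$ and $\dim F'\geq1$. Then $\Ext^2(F',F)=0$.
\end{lemma}

\begin{proof}
The dual space is $\Hom(F,F'(-1))$. It vanishes because $F'(-1)$ is semistable and $\mathsf{p}(F'(-1))<\mathsf{p}(F')$, by \eqref{eq:twist}.
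\end{proof}

\subsection{An open exhaustion}

\begin{definition}\label{def:type}
A \emph{type} of $\alpha$ is a sequence $\nu=(\beta_1,\dots,\beta_k)$ in $K^+$ with sum $\alpha$, such that $\mathsf{p}(\beta_1)>\dots>\mathsf{p}(\beta_k)$ and each $\beta_l$ of positive rank satisfies the Bogomolov inequality. Its \emph{height} is
\[
\hgt(\nu)\coloneqq\sum_l\max(\theta(\beta_l),0)+\sum_{l\,:\,\rk\beta_l=0}\max(\lambda(\beta_l),0)\ .
\]
Let $\Sigma_c(\alpha)$ be the set of types of height at most $c$, and let $\frakU_c(\alpha)\subset\Coh_\alpha$ be the locus of sheaves whose Harder--Narasimhan type lies in $\Sigma_c(\alpha)$.
\end{definition}

\begin{lemma}\label{lem:exhaustion}
The set $\Sigma_c(\alpha)$ is finite, and the $\frakU_c(\alpha)$ are quasi-compact open substacks which exhaust $\Coh_\alpha$. If a sheaf in $\frakU_c(\alpha)$ has a filtration whose factors have type $\nu$, then $\nu\in\Sigma_c(\alpha)$.
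\end{lemma}

\begin{proof}
For $\nu\in\Sigma_c(\alpha)$ we have $\theta(\alpha)-c\leq\theta(\beta_l)\leq c$. There are at most $\rk\alpha$ terms of positive rank, at most $c$ of dimension one, and at most one of dimension zero. The $\lambda(\beta_l)$ are bounded above, by $c$ in rank zero and by \eqref{eq:bog} otherwise. Their sum is fixed, so they are also bounded below. In positive rank, the first inequality of \eqref{eq:bog} and the Hodge index theorem now leave finitely many possibilities for $c_1(\beta_l)$. In rank zero, $c_1(\beta_l)$ is effective of bounded degree. Since $(\rk,c_1,\lambda)$ determines a class, $\Sigma_c(\alpha)$ is finite. It follows that $\frakU_c(\alpha)$ is bounded.

For a sheaf $F$, put
\[
\hgt(F)\coloneqq\max_{F'\subset F}\theta(F')+\max_{F'\subset F\text{ torsion}}\lambda(F')\ .
\]
If $F$ has a filtration of type $\nu$, the two sums defining $\hgt(\nu)$ are values of $\theta$ and $\lambda$ on steps of the filtration. So $\hgt(\nu)\leq\hgt(F)$. For the Harder--Narasimhan filtration equality holds, as one sees by intersecting $F'$ with its steps. This proves the last assertion. It also shows that $\hgt(F)$ is constructible in families. It can only increase under specialization, because Quot schemes are proper. Hence $\frakU_c(\alpha)$ is open.
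\end{proof}

\section{Modules and the shuffle algebra}\label{sec:shuffle}

Here we relate the Hall products of sheaves and of modules to the product \eqref{eq:shuffle}.

\subsection{Sheaves versus modules}

Let $\calA\subset\mathsf{D}^{\mathsf{b}}(X)$ be the heart of objects $V$ for which $\RHom(T,V)$ is concentrated in degree zero. We identify it with the category of finite-dimensional $A$-modules, and call its objects \emph{modules}. They are the representations $V_i=\Hom(E_i,V)$ of an acyclic quiver $Q$ with a minimal set of relations. Let $a_{ij}$ and $r_{ij}$ be the numbers of arrows and of relations from $i$ to $j$. A module of class $\alpha$ has dimension vector $d(\alpha)$ and total dimension $\lambda(\alpha)$.

For representations $V,W$ of $Q$, set
\[
C^0\coloneqq\bigoplus_i\Hom(V_i,W_i)\ ,\quad C^1\coloneqq\bigoplus_{i,j}\Hom(V_i,W_j)^{a_{ij}}\ ,\quad C^2\coloneqq\bigoplus_{i,j}\Hom(V_i,W_j)^{r_{ij}}\ .
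\]
We write $C^k(V,W)$ when the arguments matter. Let $\Rep_\alpha$ be the smooth stack of representations of $Q$, without relations, of dimension vector $d(\alpha)$. It is empty if some $d_i(\alpha)$ is negative.

\begin{recollection}\label{rec:modules}
As $A$ has global dimension at most $2$, its minimal dg resolution is freely generated by the arrows in degree $0$ and the relations in degree $-1$. So $\RHom_A(V,W)$ is computed by a complex $C^0\to C^1\to C^2$, and $\chi_{ij}=1_{i=j}-a_{ij}+r_{ij}$. For the same reason, the derived stack of modules
\[
\iota\colon\Mod_\alpha\hookrightarrow\Rep_\alpha
\]
is the derived zero locus of the section of $C^2(V,V)$ given by the relations. The stack of extensions of $V''$ by $V'$ is the total space of $\RHom_A(V'',V')[1]$. It defines a Hall product on $\coha_A\coloneqq\bigoplus_\alpha\HBM(\Mod_\alpha)$.

Both $\Mod_{\alpha(N)}$ and, through $F\mapsto F(N)$, the stack $\Coh_\alpha$ are open in the derived stack of objects of $\mathsf{D}^{\mathsf{b}}(X)$ \cite{TV}. Their stacks of extensions are likewise open in the stack of exact triangles. Virtual classes and virtual pullbacks therefore agree on the overlaps. By Serre vanishing, any quasi-compact open substack of $\Coh_\alpha$ lies in $\Mod_{\alpha(N)}$ for $N\gg0$.
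\end{recollection}

A nonzero representation $V$ of $Q$ is \emph{semistable} if $\sigma(M)\leq\sigma(V)$ for all nonzero subrepresentations $M$. This defines open substacks $\Mod^\sst_\alpha$ and $\Rep^\sst_\alpha$. The next theorem is proved in Appendix~\ref{app}.

\begin{theorem}\label{thm:comparison}
Let $\beta\in K^+$ and let $\calB$ be a bounded family of sheaves. For $N\gg0$ the following hold.
\begin{enumerate}
\item If $F\in\calB$, every submodule of $F(N)$ of class $\beta(N)$ is a subsheaf.
\item The map $F\mapsto F(N)$ identifies $\Coh^\sst_\beta$ with $\Mod^\sst_{\beta(N)}$.
\item If $F\in\calB$ is $0$-dimensional, every submodule $M\subset F(N)$ with $\theta(M)=0$ is a subsheaf.
\end{enumerate}
\end{theorem}

\subsection{The shuffle algebra}

Let $P_\alpha\coloneqq\Hb(\Rep_\alpha)$ be the ring of symmetric polynomials in the Chern roots $x_{i,a}$ of the $V_i$. We identify it with $\HBM(\Rep_\alpha)$, and set
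\[
R_\alpha\coloneqq\eu(C^2(V,V))=\prod_{i,j}\prod_{a,b}(x_{j,b}-x_{i,a})^{r_{ij}}\ ,\qquad\Sh_\alpha\coloneqq R_\alpha^{-1}P_\alpha\ ,\qquad\Sh\coloneqq\bigoplus_\alpha\Sh_\alpha\ .
\]
On the overlap of $\Coh_\alpha$ and $\Mod_{\alpha(N)}$, an element $f\in\bS$ acts as the polynomial $f^{(N)}$ of \eqref{eq:fN}. The map $\bS\to P_{\alpha(N)}$ is surjective.

\begin{definition}\label{def:varpi}
Let $Y\subset\Mod_\delta$ be the reduced closure of the open substack of skyscraper sheaves. Its class $\iota_*[Y]\in P_\delta$ is the multidegree of an irreducible cone in the space of representations of $Q$. We set $\varpi\coloneqq\iota_*[Y]/R_\delta$.
\end{definition}

\begin{example}
For $\PP^2$, the cone is that of $2\times3$ matrices of rank at most one, and the Porteous formula gives Example~\ref{ex:intro}. For $\PP^1\times\PP^1$, take $T=\calO(2,1)\oplus\calO(1,1)\oplus\calO(1,0)\oplus\calO$. The nonzero off-diagonal entries are $\chi_{12}=\chi_{23}=\chi_{34}=-2$ and $\chi_{14}=2$. The cone is the hypersurface where the first and last pairs of arrows are proportional. Thus $\varpi=(x_2-x_1+x_4-x_3)/(x_4-x_1)^2$.
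\end{example}

Let $\circ$ be the product given by \eqref{eq:shuffle} with $1_{i=j}-a_{ij}$ in place of $\chi_{ij}$. It is the Hall product of $Q$ on $\bigoplus_\alpha P_\alpha$ \cite[\S2.4]{KS}.

\begin{proposition}\label{prop:Psi}
The space $\Sh$ is an algebra under $\star$, and $\Psi(y)\coloneqq\iota_*(y)/R_\alpha$ defines an algebra morphism $\Psi\colon\coha_A\to\Sh$. For any polynomial $g$, we have $\Psi(g\cap[\Mod_\alpha]^\vir)=g$ and $\Psi(g\cap[Y])=\varpi g$.
\end{proposition}

\begin{proof}
Let $\bar p,\bar q$ be the maps in the convolution diagram of $Q$. The map $\bar q$ is the smooth total space of $C^0(V'',V')\to C^1(V'',V')$. In its base change to pairs of modules, the stack of extensions of modules is the derived zero locus of a section of $C^2(V'',V')$. Smooth base change and the self-intersection formula give, after iteration,
\begin{equation}\label{eq:product}
\iota_*(y_1*\dots*y_k)=\bar p_*\,\bar q^{\,*}\Big(\prod_{l<m}\eu\big(C^2(V^{(m)},V^{(l)})\big)\cdot\iota_*y_1\boxtimes\dots\boxtimes\iota_*y_k\Big)\ .
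\end{equation}
Here $\bar p,\bar q$ refer to flags with successive factors $V^{(1)},\dots,V^{(k)}$. For $k=2$, the operator $\bar p_*\bar q^{\,*}$ is $\circ$, and
\[
R_{\alpha'+\alpha''}=R_{\alpha'}\,R_{\alpha''}\,\eu(C^2(V'',V'))\,\eu(C^2(V',V''))\ .
\]
The kernel of $\star$ is that of $\circ$ divided by $\eu(C^2(V',V''))$. Hence
\[
R_{\alpha'+\alpha''}\cdot(f\star g)=\bar p_*\bar q^{\,*}\big(\eu(C^2(V'',V'))\cdot R_{\alpha'}f\boxtimes R_{\alpha''}g\big)\ .
\]
So $\Sh$ is closed under $\star$, and $\Psi$ is multiplicative. The last assertion follows from $\iota_*[\Mod_\alpha]^\vir=R_\alpha$ and the definition of $\varpi$.
\end{proof}

Let $\mathbf{B}\subset\Sh$ be the subalgebra generated by all the $P_\alpha$ and by $\varpi P_\delta$. One may replace the $P_\alpha$ by the polynomials in one variable. Indeed, their products at a single vertex are Schur polynomials up to sign, and the kernel between distinct vertices is trivial if sinks are placed first.

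\subsection{The limit algebra}

\begin{definition}\label{def:res}
Let $J_\alpha\subset P_\alpha$ be the sum of the spaces $P_{\alpha'}\circ P_{\alpha''}$, over all decompositions $\alpha=\alpha'+\alpha''$ into nonzero dimension vectors with $\sigma(\alpha')>\sigma(\alpha'')$. For a sequence $\nu=(\beta_1,\dots,\beta_k)$ of dimension vectors with sum $\alpha$, define
\[
\res_\nu\colon\Sh_\alpha\longrightarrow P_{\beta_1}/J_{\beta_1}\otimes\dots\otimes P_{\beta_k}/J_{\beta_k}
\]
by sending $g$ to the class of the polynomial $R_\alpha g$, with its variables divided into $k$ groups.
\end{definition}

By \cite[Theorems~5.1 and~8.1]{FR}, restriction identifies $P_\alpha/J_\alpha$ with $\Hb(\Rep^\sst_\alpha)$. Thus $\res_\nu\Psi(y)$ is the pullback of $\iota_*y$ along the direct sum map $\prod_l\Rep^\sst_{\beta_l}\to\Rep_\alpha$.

\begin{construction}
Let $\mathbf{F}$ be the free algebra on symbols $\tau_\alpha(f)$, for $\alpha\in K^+$, and $\pi(f)$, which are linear in $f\in\bS$. They have degrees $\alpha$ and $\delta$ respectively. There is an obvious morphism $\ev\colon\mathbf{F}\to\coha_X$. Define $\ev_N\colon\mathbf{F}\to\coha_A$ by
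\[
\tau_\alpha(f)\longmapsto f^{(N)}\cap[\Mod_{\alpha(N)}]^\vir\ ,\qquad\pi(f)\longmapsto f^{(N)}\cap[Y]\ .
\]
The morphism $\rho_N\coloneqq\Psi\circ\ev_N$ sends these symbols to $f^{(N)}$ and $\varpi f^{(N)}$.
\end{construction}

\begin{definition}\label{def:Y}
The algebra $\Y_X=\bigoplus_\alpha\Y_\alpha$ is the image of the morphism $\rho=(\rho_N)_N$ from $\mathbf{F}$ to
\[
\bigoplus_\alpha\Big(\prod_{N\geq0}\Sh_{\alpha(N)}\Big/\bigoplus_{N\geq0}\Sh_{\alpha(N)}\Big)\ .
\]
Let $\Y_\alpha^c\subset\Y_\alpha$ consist of the $(g_N)_N$ such that $\res_{\nu(N)}(g_N)=0$ for all $\nu\in\Sigma_c(\alpha)$ and $N\gg0$. We set $\widehat{\Y}_X\coloneqq\bigoplus_\alpha\lim_c\Y_\alpha/\Y^c_\alpha$.
\end{definition}

\begin{lemma}\label{lem:words}
Let $\frakU\subset\Coh_\alpha$ be a quasi-compact open substack, and let $w\in\mathbf{F}$ be a word of degree $\alpha$. Then $\ev(w)|_\frakU=\ev_N(w)|_\frakU$ for $N\gg0$. The bound on $N$ depends only on $\frakU$ and on the degrees in $K(X)$ of the letters of $w$.
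\end{lemma}

\begin{proof}
For a single letter, this follows from Recollection~\ref{rec:modules}. Let $w=w'w''$, with degrees $\alpha'$ and $\alpha''$. The subsheaves of class $\alpha'$ of members of $\frakU$, and the corresponding quotients, lie in quasi-compact opens $\frakU'$ and $\frakU''$. So, for $N\gg0$, the stack of extensions of sheaves over $\frakU$ is open in the stack of extensions of modules over $\frakU$. By Theorem~\ref{thm:comparison}(1) the two are equal. We conclude by induction, applied to $(\frakU',w')$ and $(\frakU'',w'')$.
\end{proof}

\section{The semistable loci}\label{sec:ss}

The purpose of this section is to prove the following result.

\begin{theorem}\label{thm:ss}
Let $\beta\in K^+$.
\begin{enumerate}
\item If $\beta$ has positive dimension, $\Hss_\beta$ is spanned by the restrictions of the $\tau_\beta(f)$. If $\beta=\ell\delta$, it is spanned by the products $\pi(f_1)*\dots*\pi(f_\ell)$.
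\item For $N\gg0$, the map $\iota_*\colon\Hss_\beta\to\HBM(\Rep^\sst_{\beta(N)})$ is injective.
\end{enumerate}
\end{theorem}

For one-dimensional sheaves on $\PP^2$, tautological generation was shown in \cite{KLMP}. Before the proof, we recall two tools. We fix $N$ as in Theorem~\ref{thm:comparison}, with $\calB$ the family of semistable sheaves of class $\beta$.

\begin{recollection}[Smooth models, {\cite[\S3]{ER}}]\label{rec:framed}
Let $W$ be a vector space of dimension $m>0$. Consider pairs $(V,s)$, where $V\in\Rep^\sst_{\beta(N)}$ and $s$ is a family of linear maps $W\to V_i$. We require that $V$ be the only subrepresentation $M$ which contains the images of $s$ and satisfies $\theta(M)\lambda(V)=\theta(V)\lambda(M)$. These pairs have a smooth fine moduli space $\calN(W)$, which is projective because $Q$ is acyclic. It is open in a vector bundle over $\Rep^\sst_{\beta(N)}$. It contains all pairs for which the maps $W\to V_i$ are surjective, so its complement has codimension at least $m-\lambda(\beta(N))$ in each fiber. We denote by $\calM(W)\subset\calN(W)$ the preimage of $\Mod^\sst_{\beta(N)}$.
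\end{recollection}

\begin{recollection}[{\cite[Theorem~B and \S7]{MMSV}}]\label{rec:MMSV}
The COHA of $0$-dimensional sheaves on $X$ is generated by $\HBM(\Coh_\delta)$, and it acts faithfully on the homology of the Hilbert schemes of points of $X$. This is the action denoted $\Psi^-$ in \emph{loc.\ cit.} and in \cite[\S6]{DPSSV1}.

To spell out faithfulness, let $\calI$ be the universal ideal sheaf on $\Hilb_j\times X$. Its derived relative Quot scheme $\calQ_j$ of length $\ell$ quotients is open in the total space of $\RHom_X(\calI,\calF)$ over $\Hilb_j\times\Coh_{\ell\delta}$. A class $y\in\HBM(\Coh_{\ell\delta})$ acts by its virtual pullback to $\calQ_j$, pushed forward to $\Hilb_j\times\Hilb_{j+\ell}$. If these correspondences vanish for all $j$, then $y=0$.
\end{recollection}

\begin{proof}[Proof of Theorem~\ref{thm:ss}]
Suppose first that $\beta$ has positive dimension. By Lemma~\ref{lem:ext}, the derived stack $\Mod^\sst_{\beta(N)}=\Coh^\sst_\beta$ is smooth. Hence $\calM\coloneqq\calM(W)$ is smooth and projective, of pure dimension $D\coloneqq m\lambda(\beta(N))-\chi(\beta,\beta)$. We regard $s$ as a morphism from the projective module $W\otimes T$ to $V$. On $\calM\times\calM$, form the cone $\calE$ of
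\[
\RHom_A(V,V')\xrightarrow{\ -\circ s\ }\Hom_A(W\otimes T,V')\ .
\]
The kernel and image of a morphism $\phi\colon V\to V'$ are zero or have the slope of $V$. So $\phi s=0$ forces $\phi=0$, while $\phi s=s'$ forces $\phi$ to be surjective, hence invertible. Since $\Ext^2(V,V')=0$, it follows that $\calE$ is a vector bundle of rank $D$. Moreover, the section of $\calE$ given by $s'$ vanishes exactly on the diagonal.

Thus $c_D(\calE)$ is a sum, with positive coefficients, of the components of the diagonal. As a correspondence, it acts invertibly on $\Hb(\calM)$. On the other hand, it is a polynomial in the Chern classes of the $V_i$ and $V'_i$. Therefore $P_{\beta(N)}\to\Hb(\calM)$ is surjective. In any given degree, $\Hb(\Coh^\sst_\beta)\to\Hb(\calM)$ is an isomorphism for $m\gg0$. This proves (1).

It also follows that $\Hb(\calN(W))\to\Hb(\calM)$ is surjective. Both varieties are projective, so the pushforward in homology is injective. If $\iota_*y=0$, smooth base change then shows that the pullback of $y$ to $\calM$ vanishes. Taking $m\gg0$, we get $y=0$. This proves (2).

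\smallskip

Now let $\beta=\ell\delta$. The ring $\bS$ surjects onto $\Hb(X\times\BGm)$, so (1) follows from Recollection~\ref{rec:MMSV}. Twisting is an automorphism of $\Coh_{\ell\delta}$, so in (2) we may take $N=0$. Let $y$ be homogeneous with $\iota_*y=0$.

The homology of $\Coh_{\ell\delta}$ is finite-dimensional in each degree. Hence finitely many $j$ suffice to detect classes of the degree of $y$ in Recollection~\ref{rec:MMSV}. By twisting, the same $j$ suffice if $\calI$ is replaced by $\calI(N')$, for any $N'$. Choose $N'$ so large that, for each of these $j$, there is an exact sequence
\[
0\longrightarrow\calK\longrightarrow W\boxtimes T\longrightarrow\calI(N')\longrightarrow0
\]
with $W$ a vector bundle on $\Hilb_j$. Ideal sheaves have homological dimension at most one, so $\calK$ is a vector bundle.

Form $\calM(W)\subset\calN(W)$ fiberwise over $\Hilb_j$. By Theorem~\ref{thm:comparison}(3), $\calM(W)$ is the relative Quot scheme of length $\ell$ quotients of $W\boxtimes T$. Inside it, the Quot scheme $\calQ_j$ of $\calI(N')$ is the derived zero locus of a section of the vector bundle $\Hom_X(\calK,\calF)$.

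The case of positive dimension applies to $\Hilb_{j+\ell}\times\BGm$, so $\Hb(\Hilb_{j+\ell})$ is generated by tautological classes. The universal kernel on $\calQ_j$ has class $\calI(N')-\calF$. Since $\ch\colon K(X)_\Q\to\Hb(X)$ is bijective, Grothendieck--Riemann--Roch expresses its tautological classes, as well as $\eu(\Hom_X(\calK,\calF))$, in terms of $\Hb(\Hilb_j)\otimes\bS$. Every matrix coefficient of the correspondence defined by $y$ therefore has the form
\[
\int_{\calM(W)}f\cap y|_{\calM(W)}=\int_{\calN(W)}f^{(0)}\cap(\iota_*y)|_{\calN(W)}\ ,\qquad f\in\Hb(\Hilb_j)\otimes\bS\ ,
\]
where the restrictions are smooth pullbacks. These integrals vanish, and so $y=0$.
\end{proof}

\section{The main theorem}\label{sec:main}

We now assemble the strata. Fix $\alpha\in K^+$ and $c$, and write $\Sigma\coloneqq\Sigma_c(\alpha)$ and $\frakU\coloneqq\frakU_c(\alpha)$. For a type $\nu=(\beta_1,\dots,\beta_k)$, put $\Hss_\nu\coloneqq\Hss_{\beta_1}\otimes\dots\otimes\Hss_{\beta_k}$.

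\subsection{Leading terms}

As $\Sigma$ is finite, the following hold for $N\gg0$ and all $\nu\in\Sigma$.
\begin{itemize}
\item The slopes $\sigma(\beta_l(N))$ are strictly decreasing, by \eqref{eq:order}.
\item Theorems~\ref{thm:comparison}(2) and~\ref{thm:ss}(2) apply to each $\beta_l$.
\item Every class in $\Hss_{\beta_l}$ is the restriction of an element of $\ev_N(\mathbf{F})$, by Theorem~\ref{thm:ss}(1) and Lemma~\ref{lem:words}.
\item Over $\frakU$, flags of sheaves of type $\nu$ coincide with flags of modules of type $\nu(N)$, as in the proof of Lemma~\ref{lem:words}.
\end{itemize}
Fix such an $N$. By the first two points, $\frakU$ is the open substack of $\Mod_{\alpha(N)}$ consisting of \emph{all} modules whose Harder--Narasimhan type is $\nu(N)$ for some $\nu\in\Sigma$.

A sequence of dimension vectors with decreasing slopes determines a concave polygon, whose vertices are the values of $(\lambda,-\theta)$ on the partial sums. We use the following standard fact:
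\begin{quote}
$(*)$\quad If a representation has a flag of such a type, its Harder--Narasimhan polygon lies on or above the polygon of the flag. If the two are equal, the flag is the Harder--Narasimhan filtration.
\end{quote}
Number the elements $\nu_1,\nu_2,\dots$ of $\Sigma$ by non-decreasing area under the polygon of $\nu_j(N)$. Let $U_j\subset\frakU$ be the union of the first $j$ strata, with $U_0=\emptyset$. By $(*)$, its complement is the locus admitting a flag of type $\nu_i$ for some $i>j$. So $U_j$ is open.

Let $\nu=\nu_j$, and let $p,q$ be the maps from the derived stack of flags of type $\nu$. By $(*)$, $p^{-1}(U_j)$ is the locus where all factors are semistable. The proper representable map $p$ sends it bijectively onto $U_j\smallsetminus U_{j-1}$. On this locus, $q$ is a composition of vector bundle stacks, by Lemma~\ref{lem:ext}. Hence $p_*q^!$ identifies $\Hss_\nu$ with the homology of the stratum, and we get an exact sequence
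\begin{equation}\label{eq:loc}
\Hss_{\nu_j}\xrightarrow{\ m_j\ }\HBM(U_j)\longrightarrow\HBM(U_{j-1})\ .
\end{equation}
Moreover, if $\tilde z_l$ is any lift of $z_l\in\Hss_{\beta_l}$, either all to $\coha_X$ or all to $\coha_A$, then
\begin{equation}\label{eq:leading}
(\tilde z_1*\dots*\tilde z_k)|_{U_j}=m_j(z_1\otimes\dots\otimes z_k)\ .
\end{equation}

\begin{proposition}\label{prop:detect}
Each $m_j$ is injective. A class $y\in\HBM(\Mod_{\alpha(N)})$ vanishes on $\frakU$ if and only if $\res_{\nu(N)}\Psi(y)=0$ for all $\nu\in\Sigma$.
\end{proposition}

\begin{proof}
Fix $j$, and put $\nu\coloneqq\nu_j$ and $Z\coloneqq\prod_l\Rep^\sst_{\beta_l(N)}$. The direct sum of a point of $Z$ either violates the relations or belongs to $U_j$. So $Z$ maps to the complement in $\Rep_{\alpha(N)}$ of the closed substack $\Mod_{\alpha(N)}\smallsetminus U_j$. It follows that $\res_{\nu(N)}\Psi(y)$ depends only on $y|_{U_j}$. This proves the ``only if'' direction.

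We claim that there is a non-zero-divisor $e_j\in\Hb(Z)$ such that
\begin{equation}\label{eq:key}
y|_{U_j}=m_j(z)\quad\Longrightarrow\quad\res_{\nu(N)}\Psi(y)=e_j\cdot\iota_*^{\otimes k}(z)\ .
\end{equation}
By the first paragraph and \eqref{eq:leading}, we may replace $y$ by a sum of products of lifts, and then use \eqref{eq:product}.

Consider the open substack of $\Rep_{\alpha(N)}$ where the area under the Harder--Narasimhan polygon is at most that for $\nu(N)$. It contains the image of $Z$. Over it, $\bar p$ is the closed immersion of the smooth Harder--Narasimhan stratum of type $\nu(N)$, by $(*)$ and \cite[\S3]{Rei}. The normal bundle of this stratum pulls back to $\bigoplus_{l<m}\Ext^1_Q(V^{(l)},V^{(m)})$ on $Z$. The self-intersection formula now gives \eqref{eq:key}, with
\[
e_j\coloneqq\prod_{l<m}\eu\big(\Ext^1_Q(V^{(l)},V^{(m)})\big)\,\eu\big(C^2(V^{(m)},V^{(l)})\big)\ .
\]
Let $\mathbb{G}_m$ scale $V^{(l)}$ with weight $l$. This gives an action of $\BGm$ on $Z$, hence an injective ring morphism $\Hb(Z)\to\Hb(Z)[u]$. All the bundles above have nonzero weight. So $e_j$ maps to a polynomial in $u$ whose leading coefficient is a nonzero integer. Thus $e_j$ is not a zero-divisor, and the claim is proved.

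By Theorem~\ref{thm:ss}(2), the right-hand side of \eqref{eq:key} is nonzero when $z\neq0$. Taking $y=0$, we see that $m_j$ is injective. If $y|_\frakU\neq0$, choose the least $j$ with $y|_{U_j}\neq0$. By \eqref{eq:loc}, $y|_{U_j}=m_j(z)$ with $z\neq0$, and so $\res_{\nu_j(N)}\Psi(y)\neq0$.
\end{proof}

\subsection{Generation and the PBW theorem}

\begin{theorem}\label{thm:PBW}
The restrictions $\coha_\beta\to\Hss_\beta$ are surjective. For any choice of graded linear sections, multiplication gives isomorphisms
\[
\bigoplus_{\nu\in\Sigma_c(\alpha)}\Hss_\nu\simeq\HBM(\frakU_c(\alpha))\qquad\text{and}\qquad\prod_{\nu}\Hss_\nu\simeq\coha_\alpha\ .
\]
The morphism $\ev\colon\mathbf{F}\to\coha_X$ has dense image. In particular, $\HBM(\frakU_c(\alpha))$ is spanned by algebraic cycles, and $\coha_X$ is concentrated in even degrees.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:ss}(1), sections exist and can be chosen with values in $\ev(\mathbf{F})$. Take any sections. By \eqref{eq:loc}, \eqref{eq:leading} and the injectivity of $m_j$, induction on $j$ shows that $\bigoplus_{i\leq j}\Hss_{\nu_i}\to\HBM(U_j)$ is bijective. This gives the first isomorphism. Products of a type outside $\Sigma_c(\alpha)$ vanish on $\frakU_c(\alpha)$, by Lemma~\ref{lem:exhaustion}. We may therefore pass to the limit over $c$, which gives the second. The remaining assertions follow by using sections with values in $\ev(\mathbf{F})$.
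\end{proof}

\subsection{The shuffle description}

\begin{theorem}\label{thm:main}
Let $X$ be a del Pezzo surface.
\begin{enumerate}
\item There is a unique algebra morphism $\Phi\colon\Y_X\to\coha_X$ such that $\Phi\circ\rho=\ev$.
\item For all $\alpha\in K^+$ and all $c$, it induces an isomorphism $\Y_\alpha/\Y^c_\alpha\simeq\HBM(\frakU_c(\alpha))$. Consequently, the shuffle product extends continuously to $\widehat{\Y}_X$, and $\Phi$ extends to an isomorphism of topological algebras $\widehat{\Y}_X\simeq\coha_X$.
\item For fixed $\alpha$ and $c$, and for every sufficiently large $N$, there is an isomorphism
\[
\mathbf{B}_{\alpha(N)}\Big/\Big(\mathbf{B}_{\alpha(N)}\cap\bigcap_{\nu\in\Sigma_c(\alpha)}\ker\res_{\nu(N)}\Big)\simeq\HBM(\frakU_c(\alpha))\ ,\qquad\Psi(y)\longmapsto y|_{\frakU_c(\alpha)}\ .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $w\in\mathbf{F}$ have degree $\alpha$. By Lemma~\ref{lem:words}, $\ev(w)$ and $\ev_N(w)$ agree on $\frakU_c(\alpha)$ for $N\gg0$. Proposition~\ref{prop:detect} then gives
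\[
\ev(w)|_{\frakU_c(\alpha)}=0\iff\rho(w)\in\Y^c_\alpha\ .
\]
Since this holds for all $c$, we have $\ker\rho\subset\ker\ev$, which proves (1). The map in (2) is injective by the same equivalence, and surjective by Theorem~\ref{thm:PBW}. The Hall product is continuous, so the rest of (2) follows from Lemma~\ref{lem:exhaustion} by passing to the limit.

For (3), we have $\rho_N(\mathbf{F})\subset\mathbf{B}\subset\Psi(\coha_A)$. The map is thus well defined and injective, by Proposition~\ref{prop:detect}. It is surjective by \eqref{eq:loc} and \eqref{eq:leading}, applied to lifts in $\ev_N(\mathbf{F})$.
\end{proof}

\appendix

\section{Submodules of large twists}\label{app}

We prove Theorem~\ref{thm:comparison}. The argument compares $\calA$ with a tilt of the category of coherent sheaves.

\subsection{Two hearts}

Let $\calC$ be the heart of complexes $V$, concentrated in degrees $-1$ and $0$, such that:
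\begin{itemize}
\item $\mathcal{H}^{-1}(V)$ is torsion-free, and all its nonzero subsheaves have $\mu\leq0$;
\item all nonzero torsion-free quotients of $\mathcal{H}^0(V)$ have $\mu>0$.
\end{itemize}
This is the usual slope tilt \cite[\S6]{Bri}. We have $\theta\geq0$ on $\calC$.

\begin{lemma}\label{lem:hearts}
\hfill
\begin{enumerate}
\item The pair $(\calC\cap\calA,\calC\cap\calA[-1])$ is a torsion pair in $\calC$, and $(\calA\cap\calC[1],\calA\cap\calC)$ is a torsion pair in $\calA$. A sheaf lying in $\calA$ lies in $\calC$.
\item Every object of $\calC$ with $\theta=0$ lies in $\calA$.
\item There is a constant $C_1\geq0$ such that $\lambda(G)\leq\theta(G)\,(\gamma\mu(G)+C_1)$ for every slope semistable torsion-free sheaf $G$ with $\mu(G)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A module $V$ has projective and injective resolutions of length at most $2$. So it is represented by a complex of sums of the $E_i$ in degrees $-2,-1,0$, and also by a complex of sums of the $E_i(-1)$ in the same degrees. Thus $\mathcal{H}^0(V)$ is a quotient of a sum of the $E_i$, and $\mathcal{H}^{-2}(V)$ is a subsheaf of a sum of the $E_i(-1)$. By Lemma~\ref{lem:tilting}(2), the cohomology of $V$ with respect to $\calC$ lies in degrees $-1$ and $0$, and $V\in\calC$ if $V$ is a sheaf. This implies (1), see \cite[Lemma~1.1.2]{Pol}.

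Put $\epsilon\coloneqq\min_i\mu(E_i)>0$. Let $G$ be slope semistable with $0\leq\mu(G)<\epsilon$. Then $\Hom(T,G)=0$ and $\Ext^2(T,G)=\Hom(G,T(-1))^\vee=0$. So $G[1]\in\calA$ and $\lambda(G)\leq0$. If $V\in\calC$ has $\theta(V)=0$, then $\mathcal{H}^{-1}(V)$ is zero or slope semistable with $\mu=0$, and $\mathcal{H}^0(V)$ has finite length. This proves (2). It also proves (3) when $\mu(G)<\epsilon$. For $\mu(G)\geq\epsilon$, divide \eqref{eq:bog} by $\mu(G)$.
\end{proof}

\subsection{The main estimate}

Let $\calB$ be a bounded family. Choose an upper bound $C_\calB\geq0$ for the ranks of its members, for $\theta$ on their subsheaves, and for $\lambda$ on their torsion subsheaves.

\begin{lemma}\label{lem:estimate}
For every $L\geq0$ there is a constant $C$ with the following property. For $N\gg0$, for all $F\in\calB$ and all submodules $M\subset F(N)$, there is a subsheaf $F'\subset F$ such that $|\theta(F')|\leq C$, $\lambda(F')\leq C$, and
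\[
e\coloneqq\theta(M)-\theta(F'(N))\geq0\ ,\qquad\lambda(M)-\lambda(F'(N))\leq\big(\tfrac12tN-L\big)\,e\ .
\]
If $e=0$, then $M=F'(N)$.
\end{lemma}

\begin{proof}
For $N\gg0$ we have $F(N)\in\calA\cap\calC$, and hence $M\in\calA\cap\calC$. Let $K$ and $M'$ be the kernel and image of $M\to F(N)$ in $\calC$. This map is a monomorphism in $\calA$, so $K$ has no nonzero subobject in $\calC\cap\calA$. Hence $K\in\calA[-1]$. It follows that $\lambda(K)\leq0$ and, by Lemma~\ref{lem:hearts}(2), that $\theta(K)>0$ unless $K=0$.

The object $M'$ is a subobject of a sheaf in $\calC$. So it is a sheaf, and the kernel of the sheaf morphism $M'\to F(N)$ is torsion-free with slopes $\mu\leq0$.

Put $L'\coloneqq(L+C_1)/\gamma$. Let $M''\subset M'$ be the step of the slope Harder--Narasimhan filtration made of the torsion and of the factors with $\mu>Nh-L'$. Let $I$ be its sheaf image in $F(N)$. Then
\[
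(Nh-L')\rk M''\leq\theta(M'')\leq\theta(I)\leq Nh\rk I+C_\calB\ .
\]
Since $\rk I\leq C_\calB$, this forces $\rk M''=\rk I$ for $N\gg0$. The kernel of $M''\to I$ is torsion-free, hence zero. So $M''=F'(N)$ for a subsheaf $F'\subset F$. The slopes of $F'$ modulo torsion lie between $-L'$ and $C_\calB$. Together with \eqref{eq:bog}, this bounds $|\theta(F')|$, and bounds $\lambda(F')$ from above.

The factors of $M'/M''$ have $0<\mu\leq Nh-L'$. Lemma~\ref{lem:hearts}(3) gives
\[
\lambda(M'/M'')\leq\big(\tfrac12tN-L\big)\,\theta(M'/M'')\ .
\]
Finally, $e=\theta(K)+\theta(M'/M'')$ and $\lambda(M)-\lambda(M'')\leq\lambda(M'/M'')$. This proves the inequalities when $tN\geq2L$. If $e=0$, then $K=0$ and $M'=M''$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:comparison}}

\begin{proof}[Proof of \textup{(1)} and \textup{(3)}]
Choose $L\geq0$ with
\[
t\kappa+Lh\geq1+\tfrac t2\,|C_\calB-\theta(\beta)|\ .
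\]
Apply Lemma~\ref{lem:estimate} to a submodule $M$ of class $\beta(N)$. Put $\eta\coloneqq\beta-[F']$ and $r\coloneqq\rk\eta$. Since $e=\theta(\eta)+Nhr\geq0$ and $\theta(\eta)$ is bounded, we have $r\geq0$ for $N\gg0$. By \eqref{eq:twist}, the second inequality of the lemma reads
\[
\lambda(\eta)+L\theta(\eta)+N\Big(\tfrac t2\,\theta(\eta)+r\,(t\kappa+Lh)\Big)\leq0\ .
\]
The first two terms are bounded below. If $r\geq1$, the coefficient of $N$ is at least $1$, because $\theta(\eta)\geq\theta(\beta)-C_\calB$. If $r=0$ and $e>0$, then $\theta(\eta)=H\cdot c_1(\eta)\geq1$, and the coefficient is at least $t/2$. Both cases are impossible for $N\gg0$. So $e=0$ and $M=F'(N)$, which proves (1).

In the situation of (3), we have $e=\theta(M)=0$, and the lemma applies directly.
\end{proof}

\begin{proof}[Proof of \textup{(2)}]
Both stacks are open in the stack of objects, so it suffices to compare their points.

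Let $\beta=\ell\delta$. Submodules of a $0$-dimensional sheaf lie in $\calC$, so they have $\sigma\leq0$. Hence such a sheaf is a semistable module. Conversely, let $V$ be a semistable module of class $\ell\delta$, and let $V'\in\calA\cap\calC[1]$ be its torsion part. Then $\theta(V')\leq0$, and semistability gives $\theta(V')=0$. By Lemma~\ref{lem:hearts}(2), $V'[-1]\in\calA$, so $V'=0$. Thus $V$ is an object of $\calC$ with $\theta=\rk=0$, that is, a $0$-dimensional sheaf.

From now on $\beta$ has positive dimension. Put $r\coloneqq\rk\beta$ and $u_N\coloneqq\lambda(\beta(N))/\theta(\beta(N))$. By \eqref{eq:twist},
\[
u_N=\tfrac12tN+O(1)\quad\text{if }r>0\ ,\qquad u_N=tN+\lambda(\beta)/\theta(\beta)\quad\text{if }r=0\ .
\]
Fix $L\geq0$ such that $u_N\geq\frac12tN-L>0$ for $N\gg0$. A module of class $\beta(N)$ is semistable if and only if $\lambda(M)\leq u_N\theta(M)$ for all its submodules $M$.

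\smallskip

\emph{From sheaves to modules.} Apply Lemma~\ref{lem:estimate} to the family of semistable sheaves $F$ of class $\beta$. For $M\subset F(N)$, it gives
\[
\lambda(M)-u_N\theta(M)\leq\lambda(F'(N))-u_N\theta(F'(N))\ .
\]
The right-hand side depends only on $N$ and on $(\rk F',\theta(F'),\lambda(F'))$, and it increases with $\lambda(F')$. There are finitely many pairs $(\rk F',\theta(F'))$, and the integer $\lambda(F')$ is bounded above. So it suffices to consider finitely many subsheaves $F'$ of semistable sheaves, chosen independently of $N$. For each of them, the right-hand side is nonpositive for $N\gg0$, by \eqref{eq:order}.

\smallskip

\emph{From modules to sheaves.} Let $V$ be a semistable module of class $\beta(N)$. It has no nonzero submodule with $\theta\leq0$, so $V\in\calA\cap\calC$. We claim that
\begin{equation}\label{eq:sub}
\lambda(K)\leq u_N\theta(K)\qquad\text{for every subobject }K\subset V\text{ in }\calC\ .
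\end{equation}
Indeed, let $K_1\in\calC\cap\calA$ be the torsion part of $K$. Then $V/K_1\in\calC\cap\calA$, so $K_1$ is a submodule of $V$. The claim follows, since $\lambda(K/K_1)\leq0\leq\theta(K/K_1)$.

Let $G$ be $\mathcal{H}^0(V)$ modulo torsion. If $G\neq0$, its last slope Harder--Narasimhan factor $G'$ is a quotient of $V$ in $\calC$. By \eqref{eq:sub} and Lemma~\ref{lem:hearts}(3), we have $u_N\leq\gamma\mu(G')+C_1$. So all slopes of $G$ are at least $Nh-L'$, where $L'\coloneqq(L+C_1)/\gamma$. Hence
\[
(Nh-L')\rk G\leq\theta(G)\leq\theta(V)=Nhr+\theta(\beta)\ ,
\]
and $\rk G\leq r$ for $N\gg0$. But $r=\rk G-\rk\mathcal{H}^{-1}(V)$, and $\mathcal{H}^{-1}(V)$ is torsion-free. Thus $\mathcal{H}^{-1}(V)=0$, and $V=F(N)$ for a sheaf $F$.

We next bound the height of $F$ independently of $N$. Every quotient of $F$ has $\theta\geq-L'r$, so every subsheaf has $\theta\leq\theta(\beta)+L'r$. If $F'\subset F$ is torsion, then $F'(N)$ is a subobject of $V$ in $\calC$, and \eqref{eq:sub} gives $\lambda(F')\leq(u_N-tN)\,\theta(F')$. For $r>0$ and $N\gg0$, the right-hand side is nonpositive. For $r=0$ it is at most $|\lambda(\beta)|$.

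So $F\in\frakU_c(\beta)$, with $c$ independent of $N$. By Lemma~\ref{lem:exhaustion}, finitely many Harder--Narasimhan types occur, and their factors form a bounded family. For $N\gg0$, the twist of the Harder--Narasimhan filtration of $F$ is therefore a filtration of $V$ by submodules, with strictly decreasing slopes by \eqref{eq:order}. As $V$ is semistable, this filtration has a single factor. Hence $F$ is semistable.
\end{proof}

\end{document}
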